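\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\SH}{\mathcal{SH}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\laz}{\mathbb{L}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\Sper}{\operatorname{Sper}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\wX}{\widetilde{\mathfrak X}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{On periodicity of torsion motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
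\maketitle

\begin{abstract}
We prove the periodicity theorem for all compact objects of the $p$-local Morel--Voevodsky category, over any field of characteristic different from $p$. An object has a $v_n$-self-map exactly when its $MGL$-motive and its real realisations have type at least $n$, and this map is unique and natural up to powers. We show that generalised Moore spectra exist over the prime field and generate the corresponding tensor ideals. If $p-1$ does not divide $n$, we also prove that every point of height $n$ of the Balmer spectrum comes from $MGL$-motives or from a real realisation.
\end{abstract}

\section{Introduction}

The Balmer spectrum of finite $p$-local spectra is a chain, whose points are separated by spectra of type $n$. The Periodicity Theorem of Hopkins and Smith \cite{HS} explains how one moves along it. Every finite spectrum of type $n$ has a self-map inducing a power of $v_n$ in complex cobordism, such maps are unique and natural up to powers, and their cones have type $n+1$. Generalised Moore spectra, telescopes and $v_n$-periodic homotopy groups all come from this theorem.

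For the motivic category $\SH(F)$, the Balmer spectrum is far larger. It contains, for instance, the isotropic Morava points of Du and Vishik \cite{DV}. To tell their levels apart, Vishik \cite{Vis} constructed, over any field of characteristic different from $p$, compact objects $X_{p,n}$ such that $v_m$ is nilpotent on the $MGL$-motive of $X_{p,n}$ precisely for $m<n$. This raises the question whether the action of $v_n$ on such a motive comes from $\SH(F)$ itself.

The earlier answers known to us concern cellular objects over special fields. Over $\mathbb C$ and for odd $p$, Stahn \cite{Sta} constructed $v_n$-self-maps on the spectra of Joachimi \cite{Joa}, and Krause \cite{Kra} produced self-maps of finite cellular spectra, including exotic ones. Over $\mathbb R$, Bhattacharya, Guillou and Li \cite{BGL} constructed an explicit $v_1$-self-map. See \cite{Mor} for a survey.

In this article we answer the question for all compact objects, cellular or not, over all such fields and at all primes. Say that $X$ has \emph{type at least $n$} if $v_0,\dots,v_{n-1}$ are nilpotent on its $MGL$-motive and all its real realisations have type at least $n$. We prove that this holds if and only if $X$ has a $v_n$-self-map, that these maps are unique and natural up to powers, and that every non-zero compact object has finite type (Theorem \ref{main}). The objects of type at least $n$ form the tensor ideal generated by one generalised Moore spectrum, defined over the prime field (Theorem \ref{moore}). This assigns a height to every point of $\Spc(\SH(F)^c)$. Finally, for $(p-1)\nmid n$, we show that every point of height $n$ comes from $MGL$-motives or from a real realisation (Theorem \ref{points}). So at these heights the classification of tensor ideals reduces to a question about motives. We do not classify the ideals of motives, and we do not treat exotic periodicities.

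The proof uses neither cell structures on $X$ nor the Steenrod algebra. The main point is that, in the bidegrees where the obstructions live, a deep stage of the Adams--Novikov tower of $X$ is indistinguishable from its \'etale realisation. We can therefore glue multiplication by a power of $v_n$ on the motive to a Hopkins--Smith map on the realisation. Fields with orderings are then reached with the norms of Bachmann and Hoyois \cite{BH}.

The comparison with topology through slices goes back to Levine \cite{Lev14}; see also \cite{GI}. We rely on its development by Bachmann, Elmanto and {\O}stv{\ae}r \cite{BEO}. The use of the Chow degree follows \cite{BKWX}, and cellular categories are compared with Galois-theoretic ones in \cite{BBX}. The gluing of central elements up to $p$-th powers is close in spirit to the periodicity sheaf used for $G$-spectra by Burklund, Hausmann, Levy and Meier \cite{BHLM}. The passage from nilpotence to uniqueness and thickness is that of \cite{HS}.

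\section{The construction of self-maps}

Let $F$ be a field of characteristic different from $p$. We write $\SH(F)$ for the $p$-localised stable motivic $\infty$-category, $\one$ for its unit, and $T=S^{2,1}$. Powers of objects are smash powers. The \emph{Chow degree} of $\pi_{a,b}$ is $a-2b$.

Compact objects are the same as dualisable ones, and form the thick subcategory generated by the $T^j\wedge U_+^\vee$ with $U$ smooth \cite[Appendix B]{LYZ}. We write $\langle X\rangle$ for the thick tensor ideal of $\SH(F)^c$ generated by $X$. By dualisability, $\langle X\wedge Y\rangle=\langle X\rangle\cap\langle Y\rangle$.

Call a field \emph{small} if it is the perfect closure of a finitely generated field. Such a field has finite virtual cohomological dimension. The category $\SH(F)$ is continuous in $F$ and does not change under perfection \cite{EK}. Hence finitely many compact objects, maps between them or their $MGL$-motives, and identities between these maps, are always defined over a small field.

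We will repeatedly use the following consequence of the binomial formula.
\begin{itemize}
\item[$(*)$] In a ring where $p$ is nilpotent, commuting elements $x,y$ with $x-y$ nilpotent satisfy $x^{p^j}=y^{p^j}$ for $j\gg0$.
\end{itemize}
Elements of bidegree $(2d,d)$ will be freely replaced by powers. So we may assume that $d$ is even, and then no signs occur in commuting them past other elements.

\subsection{The type of a compact object}

Let $\rho:\one\to\gm$ be given by $-1$, and let $C\rho$ be its cone. By Bachmann \cite{Bac18}, $\SH(F)[\rho^{-1}]$ is the category of sheaves of $p$-local spectra on the profinite space $\Sper(F)$ of orderings of $F$. The stalk at $\sigma$ is the \emph{real realisation} $\Phi_\sigma$. For an ordering induced from $\mathbb R$ it is the functor of real points. The $\Phi_\sigma$ are compatible with field extensions and are jointly conservative on $\rho$-local objects. If $F$ has no orderings, $\rho$ is nilpotent. If $2$ is invertible in the coefficients, then $\one=\one^+\oplus\one^-$, with $\rho$ nilpotent on $\one^+$ and invertible on $\one^-$.

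Let $\laz$ be the $p$-localised Lazard ring, and let $v_m$ be the coefficient of $t^{p^m}$ in the $p$-series. Then $v_0=p$, and $v_1,v_2,\dots$ are among polynomial generators of $\laz$. Put $I(m)=(v_0,\dots,v_{m-1})$. The ring $\laz$ acts on the \emph{$MGL$-motive} $MGL\wedge X$ by $MGL$-module maps.

\begin{defi}
The \emph{level} of a compact object $X$ is the least $m$ such that $v_m$ is not nilpotent on $MGL\wedge X$, or $\infty$ if there is none. The \emph{type} of $X$ is the minimum of its level and the types of the finite spectra $\Phi_\sigma X$. Objects of type $\geq n$ form a thick tensor ideal $\cC_n=\cC_n(F)$.

For $n\geq1$, a \emph{$v_n$-self-map} of $X$ is a map $f:T^{N(p^n-1)}\wedge X\to X$, $N>0$, such that $MGL\wedge f=v_n^N$ as a map of $MGL$-modules, and each $\Phi_\sigma(f)$ is a $v_n$-self-map in the topological sense. The latter means that it is invertible on $K(n)_*$ and nilpotent on $K(m)_*$ for $m\neq n$.
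\end{defi}

In terms of the algebra $A=X\wedge X^\vee$, the first condition says that $f\in\pi_{2*,*}A$ maps to $v_n^N\cdot1\in\pi_{2*,*}(MGL\wedge A)$.

\begin{lem}\label{nec}
{\rm(1)} $\cC_1=\langle\one/p\rangle$ consists of the compact objects killed by a power of $p$.

{\rm(2)} If $X$ has a $v_n$-self-map $f$, then $X\in\cC_n$ and $\Cone(f)\in\cC_{n+1}$.
\end{lem}

\begin{proof}
(1) We only need to show that $X_\qq=0$ for $X\in\cC_1$. The minus part is $\rho$-local with zero real realisations, so it vanishes. The plus part is $H\qq\wedge X$ by Morel's theorem \cite[Section 16.2]{CD}. It vanishes since $MGL_\qq\wedge X=0$.

(2) Let $\mathfrak a$ be the kernel of $\laz\to\pi_{2*,*}(MGL\wedge A)$. We have
$$\pi_{*,*}(MGL\wedge MGL\wedge A)=\pi_{*,*}(MGL\wedge A)[b_1,b_2,\dots],$$
so the map from $\laz[b]$ to this ring has kernel $\mathfrak a[b]$. This kernel contains $\eta_R(\mathfrak a)$. Thus $\mathfrak a$, and hence $\sqrt{\mathfrak a}$, is an invariant ideal.

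Suppose the level $m$ of $X$ is less than $n$. Then $\sqrt{\mathfrak a}$ contains $I(m)$ but not $v_m$. By Landweber \cite{Lan}, a non-zero homogeneous invariant element of $\laz/I(m)$ is a unit times a power of $v_m$. A non-zero element of least degree in $\sqrt{\mathfrak a}/I(m)$ would be invariant, so $\sqrt{\mathfrak a}=I(m)$. Since $v_n^N\cdot1$ comes from $\pi_{*,*}A$, we have $\eta_R(v_n^N)-v_n^N\in\mathfrak a[b]$. So $v_n^N$ is invariant modulo $I(m)$, a contradiction.

The $\Phi_\sigma X$ have type $\geq n$ by \cite[Theorem 9]{HS}. Hence $X\in\cC_n$. Finally, $v_n^{2N}$ kills the motive of $\Cone(f)$, and the real realisations of $\Cone(f)$ are $K(n)$-acyclic.
\end{proof}

From topology we use the Nilpotence Theorem \cite{DHS}: for a ring spectrum $R$, the kernel of $\pi_*R\to MU_*R$ consists of nilpotent elements. We also use the Periodicity Theorem, in the following form.

\begin{lem}\label{top}
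Let $P$ be a finite $p$-local spectrum of type $\geq n\geq1$, and $R=P\wedge P^\vee$. There is $v\in\pi_*R$ whose image in $MU_*R$ is $v_n^N$ for some $N>0$, and such that left and right multiplication by $v$ are homotopic self-maps of $R$.
\end{lem}

\begin{proof}
By \cite[Theorem 9]{HS}, there is $v$ inducing $v_n^N$ on $K(n)_*P$ and zero on $K(m)_*P$ for $m\neq n$. The element $v-v_n^N$ of $\pi_*(MU\wedge R)$ vanishes in $K(m)_*(MU\wedge R)$ for all $0\leq m\leq\infty$. Indeed, this ring is zero for $m<n$, while $v_n\in MU_*$ maps to $v_n$ in $K(n)_*MU$ and to $0$ in $K(m)_*MU$ for $m>n$. So this element is nilpotent \cite[Theorem 3]{HS}, and $(*)$ gives the first property for a power of $v$. Left and right multiplication by $v$ are both $v_n$-self-maps of $R$. They agree after a further power by \cite[Corollary 3.7]{HS}.
\end{proof}

\subsection{The \'etale comparison}

Let $k$ be a small field. By Bachmann's rigidity theorem \cite{Bac21}, $p$-complete \'etale motivic spectra over $k$ are the same as $p$-complete hypersheaves of spectra on the small \'etale site of $k$. Let $e$ be the resulting realisation functor on $\SH(k)$. Let $r$ be its stalk at a separable closure, with values in $p$-complete spectra. Both are symmetric monoidal, have right adjoints $e_*$ and $r_*$, and are compatible with field extensions. We recall their standard properties.

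\begin{itemize}
\item $r(\gm)=S^1$, once a generator of $\zz_p(1)$ is chosen.
\item $e(H\zz/p)$ is the constant sheaf $\zz/p$, and $H\zz/p\to e_*e(H\zz/p)$ represents the map from motivic to \'etale cohomology. In particular, for smooth $U$, the dualisable spectrum $r(U_+)$ is connective.
\item $r(MGL)=MU^\wedge_p$, compatibly with products and with the maps from $\laz$ (cf.\ \cite{Qui}). Indeed, $r$ takes $B\gm$ with its product to $\mathbb{CP}^\infty$. So $r(MGL)$ is complex oriented, and the resulting map from $MU$ is an isomorphism on mod $p$ homology.
\end{itemize}
If $Y\in\cC_1$, then $rY$ is a finite spectrum. If $v_m$ is nilpotent on $MGL\wedge Y$, it is nilpotent on $MU\wedge rY$, and so $K(m)_*(rY)=0$. Thus
\begin{equation}\label{levtype}
\text{type of }rY\ \geq\ \text{level of }Y.
\end{equation}

Put $B=r_*(r\one)$, a commutative algebra in $\SH(k)$. For $Y\in\cC_1$ and any $Z$,
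\begin{equation}\label{proj}
\pi_{a,b}(Y\wedge Z\wedge B)=\pi_a(rY\wedge rZ).
\end{equation}
This is formal for dualisable $Z$. Both sides commute with sums in $Z$, since $rY$ is finite and torsion. Put
$$J=\fib(\one\to MGL),\qquad J_B=\fib(\one\to B),\qquad \Delta(Z)=\fib(Z\to e_*eZ).$$
We write $\Delta_{a,b}(Z)=\pi_{a,b}\Delta(Z)$ and $\pi^{\et}_{a,b}(Z)=\pi_{a,b}(e_*eZ)$. The functor $\Delta$ commutes with smashing by dualisable objects.

Call a compact object, over any field, \emph{tame} if $p$ and $\rho$ are nilpotent on it.

\begin{prop}\label{comp}
Let $Y$ be a tame object over a small field $k$. There are $c,t\geq1$ such that:
\begin{enumerate}
\item[\rm(1)] the functor $Z\mapsto\Delta_{*,*}(Y\wedge Z)$ commutes with sums;
\item[\rm(2)] for every $Z$, the map $\pi^{\et}_{*,*}(Y\wedge Z\wedge J_B^t)\to\pi^{\et}_{*,*}(Y\wedge Z)$ is zero;
\item[\rm(3)] $\Delta_{a,b}(Y\wedge J^s)=0$ whenever $s\geq0$ and $a-2b>c-s$.
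\end{enumerate}
\end{prop}

\begin{proof}
The objects $Y$ with these properties form a thick subcategory, stable under Tate twists. (For an extension, add the two numbers $t$.) Tame objects lie in $\langle C\rangle$, where $C=\one/p\wedge C\rho$. So we may assume that $Y=U_+^\vee\wedge C$ with $U$ smooth.

\emph{Galois cohomology.} The stalk of $e(C\rho)$ is a sum of two copies of $S^1$. Its $\pi_1$ is the extension $\Lambda$ of $\zz_p$ by $\zz_p(1)$ given by the Kummer class of $-1$. Hence, for any $Z$, each homotopy sheaf of $e(C\wedge Z)$ has the form $\Lambda\otimes G$, where $G$ is killed by $p^2$.

These sheaves have no cohomology above degree $\operatorname{cd}_pk(\sqrt{-1})$. For odd $p$, this number is $\operatorname{cd}_pk$. For $p=2$, use Shapiro's lemma, since $\Lambda/2$ is the permutation module of $k[x]/(x^2+1)$. So the descent spectral sequence for $\pi^{\et}_{*,*}(Y\wedge Z)$ converges, with a filtration whose length $t$ is independent of $Z$. This gives (1).

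The map $r(J_B)\to r(\one)$ is null, because the counit splits $r(\one)\to r(B)$. So smashing with $J_B\to\one$ induces zero on homotopy sheaves and raises the descent filtration. This gives (2).

\emph{Motivic cohomology.} Let $K/k$ be finitely generated, and put $i=-a-1$, $q=-b$. By the Beilinson--Lichtenbaum conjecture, proved by Rost and Voevodsky \cite{Voe},
\begin{equation}\label{BL}
\Delta_{a,b}(H\zz/p)(K)=
\begin{cases}
H^i_{\et}(K,\mu_p^{\otimes q}),& i>q,\\
0,& i\leq q.
\end{cases}
\end{equation}
Let $c\geq1$ bound $\operatorname{cd}_pK(\sqrt{-1})$ for all residue fields $K$ of $U$. For such $K$ and $i>c$, multiplication by $\rho$ is an isomorphism
$$H^i_{\et}(K,\mu_p^{\otimes q})\longrightarrow H^{i+1}_{\et}(K,\mu_p^{\otimes (q+1)}).$$
Indeed, both groups vanish if $p$ is odd or $\sqrt{-1}\in K$. Otherwise use the exact sequence of the quadratic extension $K(\sqrt{-1})/K$.

So $\Delta_{a,b}(C\rho\wedge H\zz/p)(K)$ can be non-zero only if $q\leq i\leq c$, and then $a-2b=2q-i-1<c$. Twisting by $T$ does not change the Chow degree. The coniveau spectral sequence of $U$ therefore gives
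\begin{equation}\label{HZ}
\Delta_{a,b}(Y\wedge T^l\wedge H\zz)=0\qquad\text{for }a-2b>c\text{ and all }l.
\end{equation}

\emph{Slices.} Write $f_j$ and $s_j$ for effective covers and slices. By the Hopkins--Morel--Hoyois theorem, $s_jMGL=T^j\wedge H\zz\otimes\laz_j$ \cite{Hoy,Spi}. The object $J$ is built from cells $\Sigma^{-1}T^l$ with $l\geq1$. So it is $1$-effective, and connective for the homotopy $t$-structure. Also, $MGL\wedge J^u$ is a sum of objects $\Sigma^{-u}T^l\wedge MGL$ with $l\geq u$, finitely many for each $l$.

Consider the triangles $J^{u+1}\to J^u\to MGL\wedge J^u$. Since $J^u$ is $u$-effective, they show that $J^s/f_jJ^s$ is a finite extension of objects $\Sigma^{-u}T^l\wedge H\zz$ with $u\geq s$. By (\ref{HZ}),
\begin{equation}\label{trunc}
\Delta_{a,b}(Y\wedge J^s/f_jJ^s)=0\qquad\text{for }a-2b>c-s\text{ and all }j.
\end{equation}

\emph{Convergence.} Over a field of finite virtual $p$-cohomological dimension, one has $\lim_j(C\wedge f_jE)=0$ for every connective $E$. This is the extension of Levine's convergence theorem \cite{Lev13} proved in \cite[Section 5, Theorem 5.3]{BEO}; see also \cite[Section 5]{BHop}. As $U_+^\vee$ is dualisable, $\lim_j(Y\wedge f_jJ^s)=0$.

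On the \'etale side, $f_jJ^s$ is the smash product of $\gm^j$ with a very effective spectrum \cite[Proposition 4]{Bac17}. So the connectivity of $r(Y\wedge f_jJ^s)$ tends to infinity with $j$. By the bound on Galois cohomology, each group $\pi^{\et}_{a,b}(Y\wedge f_jJ^s)$ vanishes for $j\gg0$.

Hence $\Delta_{*,*}(Y\wedge J^s)=\pi_{*,*}\lim_j\Delta(Y\wedge J^s/f_jJ^s)$. Now (3) follows from (\ref{trunc}) and the Milnor sequence.
\end{proof}

\begin{cor}\label{zero}
With $s=c+2$, the map $\pi_{a,b}(Y\wedge J^s\wedge J_B^t)\to\pi_{a,b}(Y\wedge J^s)$ is zero whenever $a-2b\geq-1$.
\end{cor}

\begin{proof}
By (3), the target embeds into $\pi^{\et}_{a,b}(Y\wedge J^s)$. Apply (2).
\end{proof}

\begin{cor}\label{nilp}
Let $F$ be arbitrary, $X\in\cC_1(F)$ and $f:T^d\wedge X\to X$. If $MGL\wedge f$ and all $\Phi_\sigma(f)$ are nilpotent, then $f$ is nilpotent.
\end{cor}

\begin{proof}
First let $X$ be tame. We may assume that $MGL\wedge f=0$ and that the field is small. Regard $f$ as an element of $\pi_{2d,d}A$, where $A=X\wedge X^\vee$. By the Nilpotence Theorem, we may also assume that $r(f)=0$. Then $f$ lifts to $A\wedge J$ and, by (\ref{proj}), to $A\wedge J_B$. So $f^{s+t}$ lifts to $A\wedge J^s\wedge J_B^t$, and it vanishes by Corollary \ref{zero} for $Y=A$.

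In general, $X\wedge C\rho$ is tame. So the telescope $X[f^{-1}]$ is killed by smashing with $C\rho$, that is, it is $\rho$-local. Its real realisations vanish, so it is zero. As $X$ is compact, $f$ is nilpotent.
\end{proof}

\subsection{The case of a tame object}

We need a way of gluing central elements. For an associative algebra $R$ in $\SH(k)$, \emph{central} will mean central in the ring $\pi_{*,*}R$.

\begin{lem}\label{glue}
Let $S\mapsto R_S$ be a diagram of associative algebras, each killed by a power of $p$, indexed by the non-empty subsets of $\{1,\dots,m\}$. Let $R$ be its limit, and let $x_S\in\pi_{2d,d}R_S$ be a compatible family of central elements. Then:
\begin{enumerate}
\item[\rm(1)] the kernel of $\pi_{*,*}R\to\prod_S\pi_{*,*}R_S$ is a nilpotent ideal;
\item[\rm(2)] for some $j$, the family $(x_S^{p^j})$ lifts to a central element of $\pi_{2*,*}R$.
\end{enumerate}
\end{lem}

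\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. We have $R=R'\times_{R''}R_{\{m\}}$, where $R'=\lim R_S$ and $R''=\lim R_{S\cup\{m\}}$, both over the non-empty $S\subset\{1,\dots,m-1\}$.

The Mayer--Vietoris boundary $\partial:\pi_{*+1,*}R''\to\pi_{*,*}R$ is a map of $\pi_{*,*}R$-bimodules. Its image is the kernel of the map to $\pi_{*,*}R'\times\pi_{*,*}R_{\{m\}}$. This image has square zero, because it maps to zero in $\pi_{*,*}R''$. This proves (1).

After passing to a $p$-power, we have central lifts $x'$ in $R'$ and $x''$ in $R''$. By (1) for $R''$, the images of $x'$ and $x_{\{m\}}$ in $\pi_{*,*}R''$ differ from $x''$ by nilpotent elements. By $(*)$, all three agree after a further $p$-power. So there is $x\in\pi_{2*,*}R$ lifting them.

For any $y$, the commutator $[x,y]$ lies in the image of $\partial$. The element $x$ commutes with this image, as $x''$ is central. Hence $[x^q,y]=qx^{q-1}[x,y]$. This is zero if $q$ is a power of $p$ killing $R$.
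\end{proof}

\begin{prop}\label{tame}
Every tame object $X$ of level $\geq n\geq1$ has a $v_n$-self-map.
\end{prop}

\begin{proof}
We may assume that the field is small. The real realisations of $X$ vanish. So we need to lift a power of $v_n$ from $\pi_{2*,*}(A\wedge MGL)$ to $\pi_{2*,*}A$, where $A=X\wedge X^\vee$.

Take $s,t$ from Corollary \ref{zero} for $Y=A$. Consider the list $E_1,\dots,E_{s+t}$ of commutative algebras made of $s$ copies of $MGL$ followed by $t$ copies of $B$. Put $R_S=A\wedge\bigwedge_{i\in S}E_i$. The total fibre of a smash product of maps is the smash product of their fibres, so
$$R=\lim_{S\neq\emptyset}R_S=\Cone(A\wedge J^s\wedge J_B^t\to A).$$

By (\ref{levtype}), Lemma \ref{top} applies to $rX$ and gives $v\in\pi_{2d}(rA)$ with $d=N(p^n-1)$. Define $x_i\in\pi_{2d,d}(A\wedge E_i)$ to be $v_n^N$ if $E_i=MGL$, and the element corresponding to $v$ under (\ref{proj}) if $E_i=B$.

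The image of $x_i$ in $R_S$ is central for every $S\ni i$. For $E_i=MGL$ this is clear. For $E_i=B$ it follows from (\ref{proj}), since left and right multiplication by $v$ agree on $rA$.

We claim that, after passing to a $p$-power, $x_i$ and $x_j$ agree in $R_{\{i,j\}}$. There are three cases.
\begin{itemize}
\item $E_i=E_j=MGL$. Here $\eta_R(v_n)-v_n$ lies in the ideal generated by $I(n)$, which acts nilpotently. Apply $(*)$.
\item $E_i=MGL$, $E_j=B$. By (\ref{proj}), this is the equality $v=v_n^N$ in $MU_*(rA)$.
\item $E_i=E_j=B$. By (\ref{proj}), we are comparing two elements in the homotopy of the ring spectrum $rA\wedge rB$. By the previous case, both become $v_n^N$ after smashing with $MGL$. So their difference vanishes in $MU_*(rA\wedge rB)$, and is nilpotent by the Nilpotence Theorem. Apply $(*)$.
\end{itemize}

By Lemma \ref{glue}, after increasing $N$ there is $x\in\pi_{2d,d}R$ mapping to $v_n^N$ in $A\wedge E_1$. Its boundary lies in $\pi_{2d-1,d}(A\wedge J^s\wedge J_B^t)$, in Chow degree $-1$. By Corollary \ref{zero}, this boundary vanishes in $A\wedge J^s$, and hence in $A\wedge J$. There it is the obstruction to lifting $v_n^N$ to $\pi_{2d,d}A$.
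\end{proof}

\subsection{From one object to its tensor ideal}

The field $F$ is again arbitrary. The next argument follows \cite[Section 3]{HS}.

\begin{prop}\label{thick}
{\rm(1)} Let $f,f'$ be $v_n$-self-maps of $X,X'$. They have positive powers of the same degree such that $g\circ f^i=f'^j\circ g$ for every $g:X\to X'$.

{\rm(2)} The objects having a $v_n$-self-map form a thick tensor ideal.
\end{prop}

\begin{proof}
(1) We may assume that $f$ and $f'$ have the same degree. Then $h=f^\vee\wedge 1$ and $h'=1\wedge f'$ are commuting $v_n$-self-maps of $X^\vee\wedge X'$. This object is in $\cC_1$ by Lemma \ref{nec}.

For each $\sigma$, we have $\Phi_\sigma(h^j)=\Phi_\sigma(h'^j)$ for some $j$, by \cite[Corollary 3.7]{HS}. This equality persists in a neighbourhood of $\sigma$. As $\Sper(F)$ is compact, one $j$ serves for all $\sigma$. Then $h^j-h'^j$ is nilpotent by Corollary \ref{nilp}, and $h,h'$ have a common power by $(*)$. Apply it to $g\in\pi_{0,0}(X^\vee\wedge X')$.

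(2) Shifts and smash products with compact objects are clear. By (1), any idempotent of $X$ commutes with a power of $f$, which settles retracts.

Let $X\to X'\to X''$ be an exact triangle, where $X$ and $X'$ have $v_n$-self-maps. By (1), powers of these extend to a morphism of triangles $(f,f',f'')$. Each $\Phi_\sigma(f'')$ is a $v_n$-self-map, by the long exact sequences in Morava K-theory. On motives, $(0,0,MGL\wedge f''-v_n^N)$ is a morphism of triangles, so its third component has square zero. By $(*)$, a power of $f''$ is a $v_n$-self-map.
\end{proof}

Call $W\in\cC_n(F)$ an \emph{$n$-generator} if $\langle W_E\rangle=\cC_n(E)$ for every extension $E/F$. By Lemma \ref{nec}, $\one/p$ is a $1$-generator.

\begin{lem}\label{gen}
If $f$ is a $v_n$-self-map of an $n$-generator $W$, then $\Cone(f)$ is an $(n+1)$-generator.
\end{lem}

\begin{proof}
The cone lies in $\cC_{n+1}$ by Lemma \ref{nec}. Work over $E$, and let $X\in\cC_{n+1}(E)$. The map $1_X\wedge f$ is nilpotent on the $MGL$-motive. Its real realisations are nilpotent in all Morava K-theories, hence nilpotent. By Corollary \ref{nilp}, $1_X\wedge f^j=0$ for some $j$. So $X\wedge W$ is a retract of $X\wedge\Cone(f^j)$, which lies in $\langle\Cone(f)\rangle$. Finally, $X\in\langle X\rangle\cap\langle W\rangle=\langle X\wedge W\rangle$.
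\end{proof}

Over a field without orderings, all objects of $\cC_1$ are tame. Applying Proposition \ref{tame} and Lemma \ref{gen} in turn, we get $n$-generators $M'_n$ with $v_n$-self-maps $g_n$, where
\begin{equation}\label{tower}
M'_1=\one/p,\qquad M'_{n+1}=\Cone(g_n).
\end{equation}
This covers the prime fields of positive characteristic.

\subsection{The case of the field $\qq$}

Let $K=\qq(\sqrt{-1})$. We will transport (\ref{tower}) from $K$ to $\qq$ with the norm functor $\Nm$ of Bachmann and Hoyois. It is defined before $p$-localisation. This is harmless, as compact $p$-torsion objects are the same in both settings. We use the following properties from \cite[Sections 4, 5 and 16]{BH}.
\begin{itemize}
\item $\Nm$ is symmetric monoidal and preserves sifted colimits and the zero object. It extends Weil restriction of smooth quasi-projective varieties, and $\Nm(T)=T^2$.
\item $\Nm(Z)_K=Z\wedge\overline Z$, where the bar denotes conjugation.
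\item $\Nm(Z\oplus Z')$ is the sum of $\Nm(Z)$, $\Nm(Z')$ and an object induced from $K$.
\item There is a map of commutative algebras $\mu:\Nm(MGL)\to MGL$, which becomes the multiplication over $K$.
\end{itemize}

Let $\wX$ be the reduced \v{C}ech object of $\operatorname{Spec}K$ over $\qq$. Smashing with it kills induced objects. An object $Y$ over $\qq$ is zero as soon as
\begin{equation}\label{tests}
Y_K=0\quad\text{and}\quad Y\wedge\wX=0.
\end{equation}
The functor $\Psi=\Nm(-)\wedge\wX$ preserves sifted colimits and finite sums. So it preserves all colimits, and in particular it is exact.

Let $\Phi$ be the real realisation over $\qq$. As $\Phi(\wX)$ is the unit, $\Phi\circ\Nm=\Phi\circ\Psi$ is symmetric monoidal and preserves colimits. It sends a smooth quasi-projective $K$-variety $U$ to $U(\mathbb C)$. Hence it is the complex realisation (cf.\ \cite[Section 11]{BH}).

\begin{lem}\label{norm}
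Let $f$ be a $v_n$-self-map of an object $Z$ over $K$. Then $\Nm(Z)$ is compact and $p$-torsion, and $\Nm(f)$ is a $v_n$-self-map of it.
\end{lem}

\begin{proof}
The object $\Nm(Z)$ is dualisable, hence compact. Since $\Psi$ is additive, $\Nm(Z)[1/p]$ satisfies (\ref{tests}), so it is zero.

Let $A=Z\wedge Z^\vee$. The image of $f$ in $\pi_{2*,*}(MGL\wedge A)$ is $v_n^N\cdot1$. So the image of $\Nm(f)$ in $\pi_{2*,*}(MGL\wedge\Nm(A))$ is $u\cdot1$, where $u=\mu(\Nm(v_n^N))$. Over $K$, we have $u=v_n^{2N}$. The ring $\pi_{2*,*}MGL$ is the Lazard ring over both fields \cite{Hoy}, so $u=v_n^{2N}$ over $\qq$ as well.

Finally, $\Phi(\Nm(f))$ is the complex realisation of $f$. This is a self-map of a finite spectrum of type $\geq n$, and it induces $v_n^N$ after smashing with $MU$. So it is a $v_n$-self-map.
\end{proof}

\begin{prop}\label{overQ}
Let $M'_n$ be the objects {\rm(\ref{tower})} over $K$. Then $W_n=\Nm(M'_n)$ is an $n$-generator over $\qq$, and it has a $v_n$-self-map.
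\end{prop}

\begin{proof}
By Lemmas \ref{norm} and \ref{nec}, $W_n$ has the $v_n$-self-map $\Nm(g_n)$ and lies in $\cC_n$. Put $V_1=\one/p$ and $V_n=\Cone(\Nm(g_{n-1}))$ for $n>1$. By induction on $n$ and Lemma \ref{gen}, $V_n$ is an $n$-generator. It remains to show that $V_n\in\langle W_n\rangle$.

Let $\Theta$ be the finite localisation of $\one$ away from $\langle W_n\rangle$. We need $V_n\wedge\Theta=0$, and we check (\ref{tests}). Over $K$, both $M'_n$ and its conjugate generate $\cC_n(K)$. Hence so does their smash product $(W_n)_K$, and $(V_n\wedge\Theta)_K=0$. By exactness of $\Psi$, we have $V_n\wedge\wX\cong W_n\wedge\wX$. Hence $V_n\wedge\Theta\wedge\wX=0$.
\end{proof}

\section{The results}

We can now state the motivic counterpart of \cite[Theorem 9]{HS}.

\begin{thm}\label{main}
Let $p$ be any prime, $F$ a field of characteristic different from $p$, and $X$ a compact $p$-local motivic spectrum over $F$.
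\begin{enumerate}
\item[\rm(1)] For $n\geq1$, the object $X$ has a $v_n$-self-map if and only if its type is at least $n$.
\item[\rm(2)] Any two $v_n$-self-maps of $X$ have a common power. Any map between objects of type at least $n$ commutes with suitable powers of their $v_n$-self-maps.
\item[\rm(3)] If $X\neq0$, its type $n$ is finite. If $n\geq1$, its $v_n$-self-maps are not nilpotent.
\end{enumerate}
\end{thm}

\begin{proof}
By (\ref{tower}) and Proposition \ref{overQ}, over the prime field there is an $n$-generator with a $v_n$-self-map. By Proposition \ref{thick}(2), every object of $\cC_n(F)$ has a $v_n$-self-map. The converse is Lemma \ref{nec}, and (2) is Proposition \ref{thick}(1).

In (3), non-nilpotence is immediate from the definitions. So suppose that $X$ has infinite type; we show that $X=0$. Its real realisations vanish. By Corollary \ref{nilp}, applied to the identity map, it is enough to prove that $MGL\wedge X=0$.

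We may assume that $F$ is perfect and that $X$ comes from a small subfield $k$. For each $m$, the level of $X$ is at least $m$ over some small field between $k$ and $F$. So $rX=0$ by (\ref{levtype}), and hence $eX=0$. Therefore, over $k$,
$$H\zz/p\wedge X=\Delta(H\zz/p)\wedge X.$$
By (\ref{BL}), $\Delta(H\zz/p)$ is bounded above for the homotopy $t$-structure. Smashing with $U_+^\vee$, and so with any compact object, preserves this property. So does base change to $F$. Thus, over $F$, there is $\beta$ such that the homotopy modules $\underline\pi_l(H\zz/p\wedge X)$ vanish for $l>\beta$.

Suppose $MGL\wedge X\neq0$. It is bounded below, so it has a lowest non-zero homotopy module, say in degree $i$. For $m\geq1$, let $k(m)$ be the quotient of $MGL$ by $p$ and by all polynomial generators of $\laz$ other than $v_m$. Then $k(m)/v_m=H\zz/p$ \cite{Hoy}.

Killing generators of positive degree does not change $\underline\pi_i$, and $p$ is nilpotent on $X$. So $\underline\pi_i(k(m)\wedge X)\neq0$. The kernel of $v_m$ on $\underline\pi_l(k(m)\wedge X)$ is, up to a twist, a quotient of $\underline\pi_{l+p^m}(H\zz/p\wedge X)$. If $i+p^m>\beta$, this kernel vanishes for all $l\geq i$. Then $v_m$ is not nilpotent on $k(m)\wedge X$, hence not on $MGL\wedge X$. This is a contradiction.
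\end{proof}

\begin{rem}
If $F$ has no orderings, type and level coincide. If $p$ is odd, we may apply the theorem to $X\wedge\one^+$, since $MGL\wedge\one^-=0$. In both cases, \emph{a power of $v_n$ on the $MGL$-motive of $X$ is induced by a self-map of $X$ exactly when the level of $X$ is at least $n$}. This applies to the spaces $X_{p,n}$ of \cite{Vis}.

For $p=2$ and $F=\mathbb R$, the level alone is not enough (compare \cite{BGL}). The cone $X$ of the hyperbolic element $1+\langle-1\rangle$ has level $1$ and real realisation $S^0\vee S^1$. Suppose $f$ induces $v_1^N$ on its motive. Then the complex points of $\Cone(f)$ are $K(1)$-acyclic. By the description of finite $C_2$-spectra in \cite{BS}, its real points are rationally acyclic. This is impossible, as $\Phi(f)$ has positive degree.
\end{rem}

\begin{thm}\label{moore}
Over each prime field of characteristic different from $p$, there are positive integers $N_1,N_2,\dots$ and finite cellular spectra $M_n$, $n\geq1$, with
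$$MGL\wedge M_n\cong MGL/(p,v_1^{N_1},\dots,v_{n-1}^{N_{n-1}}).$$
Over every extension $F$, the object $M_n$ has type exactly $n$, and $\langle M_n\rangle$ consists of all compact objects of type at least $n$.
\end{thm}

\begin{proof}
Put $M_1=\one/p$, and let $M_{n+1}$ be the cone of a $v_n$-self-map of $M_n$. By Theorem \ref{main} and Lemma \ref{gen}, this is well defined and $M_n$ is an $n$-generator. Its motive is as stated. The spectrum $rM_n$ has $MU$-homology $\laz/(p,v_1^{N_1},\dots,v_{n-1}^{N_{n-1}})$, so it has type $n$. By (\ref{levtype}), the level of $M_n$ is $n$ over every small field, hence over every field.
\end{proof}

Put $M_0=\one$. Define the \emph{height} of a point $\mathfrak p\in\Spc(\SH(F)^c)$ as the supremum of those $n$ with $M_n\notin\mathfrak p$. By Theorem \ref{moore}, it is independent of all choices. The points of height $\geq n$ form the closed set $\operatorname{supp}(M_n)$, whose complement is quasi-compact.

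\begin{thm}\label{points}
Suppose that $p-1$ does not divide $n$. Then every point of height $n$ of $\Spc(\SH(F)^c)$ is the preimage of a prime ideal of compact $MGL$-modules, or the preimage of a prime ideal of finite spectra under some $\Phi_\sigma$.
\end{thm}

\begin{proof}
We first show that $MGL$ detects smash nilpotence once a $v_n$-self-map is inverted.

\begin{lem}\label{smash}
Let $(p-1)\nmid n$, and let $f$ be a $v_n$-self-map of a tame object $M$. Let $g$ be a map of compact objects with $MGL\wedge g=0$. Then $f^a\wedge g^{\wedge u}=0$ for some $a,u\geq1$.
\end{lem}

\begin{proof}
We may assume that the field is small and, by duality, that $g$ is a map $\one\to Z$. Put $A=M\wedge M^\vee$. Consider $x=1\wedge g$ in the homotopy of the algebra $A\wedge\bigoplus_{u\geq0}Z^u$. We need to show that $f^ax^u=0$.

By the Nilpotence Theorem, $r(x^m)=0$ for some $m$. So $x^m$ lifts to $A\wedge Z^m\wedge J_B$. Let $t$ be given by Proposition \ref{comp} for $A$. Then $x^{mt}$ vanishes in $\pi^{\et}_{0,0}(A\wedge Z^{mt})$, so it comes from an element of $\Delta_{0,0}(A\wedge Z^{mt})$.

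Put $u=mt+n^2+1$ and $Y=A\wedge Z^u$. Smashing that element with $g^{\wedge(n^2+1)}$, we get $y\in\pi_{0,0}\Delta(Y)$ which maps to $x^u$. Since $g$ lifts to $Z\wedge J$, the element $y$ has filtration $>n^2$ in the Adams--Novikov spectral sequence of $\Delta(Y)$.

The $E_2$-term of this spectral sequence is $\operatorname{Ext}^s_{\laz[b]}(\laz,G)$, where $G=\pi_{*,*}(MGL\wedge\Delta(Y))$. As $\Delta(Y)=Y\wedge\Delta(\one)$, the comodule $G$ is killed by a power of $I(n)$, and $f$ acts on it as $v_n^N$. For such comodules,
$$\operatorname{Ext}^s_{\laz[b]}(\laz,v_n^{-1}G)=0\qquad\text{for }s>n^2.$$
This follows, after filtering by powers of $I(n)$, from the Miller--Ravenel change of rings and Morava's vanishing theorem for $(p-1)\nmid n$ \cite[Theorems 6.1.1 and 6.2.10]{Rav}. So an element of filtration $s>n^2$ is moved to filtration $s+1$ by some power of $f$. Thus $f^ay$ has arbitrarily high filtration for large $a$.

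All the elements $f^ay$ have Chow degree $0$. By parts (1) and (3) of Proposition \ref{comp},
$$\pi_{2*,*}(\Delta(Y)\wedge J^s)=\Delta_{2*,*}(Y\wedge J^s)=0\qquad\text{for }s\gg0.$$
Hence $f^ay=0$ for large $a$, and so $f^ax^u=0$.
\end{proof}

Let $\mathfrak p$ have height $n$. The prime $p$ is odd, so $\mathfrak p$ contains $\one^+$ or $\one^-$. In the first case, $\mathfrak p$ comes from the category of compact sheaves of spectra on $\Sper(F)$. This category is the filtered colimit, over the finite quotients of $\Sper(F)$, of finite products of the category of finite $p$-local spectra. So each of its primes comes from a stalk.

Now let $\one^-\in\mathfrak p$. Then $M=M_n\wedge\one^+$ is tame and is not in $\mathfrak p$. Let $f$ be a $v_n$-self-map of $M$. Its cone lies in $\cC_{n+1}\subset\mathfrak p$, so $f$ is invertible modulo $\mathfrak p$.

We claim that the ideal generated by the motives of objects of $\mathfrak p$ contains no $MGL\wedge Q$ with $Q\notin\mathfrak p$. Otherwise $MGL\wedge Q\in\langle MGL\wedge Y\rangle$ for a single $Y\in\mathfrak p$. Let $\xi$ be the map to $\one$ from the fibre of $\one\to Y\wedge Y^\vee$. It is invertible modulo $\mathfrak p$.

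In a rigid category, an object lies in $\langle Y\rangle$ exactly when its identity map is killed by a smash power of $\xi$ \cite[Section 2]{Bal18}. Applying this to compact $MGL$-modules, we find $j$ such that $g=\xi^{\wedge j}\wedge 1_Q$ has $MGL\wedge g=0$. By Lemma \ref{smash}, $f^a\wedge g^{\wedge u}=0$. This map is also invertible modulo $\mathfrak p$, so its target $M\wedge Q^u$ lies in $\mathfrak p$. This contradicts primality, and proves the claim.

The motives of the objects outside $\mathfrak p$ form a multiplicative family. By \cite[Lemma 2.2]{Bal05}, some prime ideal of compact $MGL$-modules contains the motives of the objects of $\mathfrak p$ and avoids this family. Its preimage is $\mathfrak p$.
\end{proof}

This gives a thick subcategory theorem at height $n$, relative to motives.

\begin{cor}
Let $(p-1)\nmid n$, and let $X,Y\in\cC_n(F)$. Then $X\in\langle Y\oplus M_{n+1}\rangle$ if and only if the corresponding inclusion holds for the $MGL$-motives and for all real realisations.
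\end{cor}

\begin{proof}
Necessity is clear. Conversely, we must show that every prime containing $Y\oplus M_{n+1}$ contains $X$. Such a prime has height at most $n$. If its height is less than $n$, it contains $\cC_n$. If its height is $n$, it contains $X$ by Theorem \ref{points} and the hypothesis.
\end{proof}

\end{document}
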